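\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathbb M}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\diag}{diag}

\title{A simple stable group which is not ample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a torsion-free subgroup of $\SL_2(\mathbb C)$ whose theory is stable and not $5$-ample, and has only simple groups as models. Thus a stable group which is not ample need not be solvable-by-finite. We also describe types and forking in this theory.
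\end{abstract}

\section{Introduction}

Pillay's ample hierarchy \cite{Pi00} grades stable theories by the complexity of forking. As in \cite{OT}, we work with the version due to Evans. We write $\perp$ for forking independence and $\acl$ for imaginary algebraic closure.

\begin{definition}[\cite{Ev}]\label{ample}
A stable theory is \emph{$n$-ample} if, over some parameters, there are tuples $a_0,\dots,a_n$ with

(i) $a_0\not\perp a_n$;

(ii) $a_0\dots a_{i-1}\perp_{a_i}a_{i+1}\dots a_n$ for $1\le i<n$;

(iii) $\acl(a_0\dots a_{i-1}a_i)\cap\acl(a_0\dots a_{i-1}a_{i+1})=\acl(a_0\dots a_{i-1})$ for $0\le i<n$.

\noindent It is \emph{ample} if this holds for every $n$.
\end{definition}

The first levels of the hierarchy put strong restrictions on groups. A stable group which is not $1$-ample is abelian-by-finite \cite{HP}. A group of finite Morley rank which is not $2$-ample is nilpotent-by-finite \cite{Pi95}, and Wagner \cite{Wa98} extended this to further classes of stable groups. Baudisch's group \cite{Bau} shows that nilpotent cannot be replaced by abelian. At the other end, a stable theory interpreting an infinite field is ample \cite{Pi00}. So the Cherlin--Zilber conjecture predicts that infinite simple groups of finite Morley rank are ample.

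Sela's theorem that free groups are stable \cite{Se8} provided a candidate for a nonsolvable group at a finite level, and Pillay \cite{Pi08} conjectured that they are not $3$-ample. Ould Houcine and Tent \cite{OT} proved instead that all nonabelian torsion-free hyperbolic groups are ample; see \cite{Sk1} for other witnesses. Free groups nevertheless interpret no infinite field \cite{Sk2}. This raises the question whether ampleness is forced on every stable group that is far from nilpotent. We show that it is not.

\begin{theorem}\label{main}
There is a countable torsion-free nonabelian subgroup $G$ of $\SL_2(\mathbb C)$ such that, in the language of groups,

(i) $\Th(G)$ is stable;

(ii) $\Th(G)$ is not $5$-ample;

(iii) if $g,h\in G$ are nontrivial, then $h$ is a product of three conjugates of $g$.
\end{theorem}

\begin{corollary}
Every group elementarily equivalent to $G$ is an infinite simple stable group which is not ample, and hence interprets no infinite field.
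\end{corollary}

To our knowledge, all the non-ample stable groups known before are nilpotent-by-finite. We do not know whether $5$ can be lowered to $3$, and we make no claim about groups of finite Morley rank.

The construction is suggested by \cite{OT}. There the two ends of the ample sequence fork because two of their elements bound a surface. We obtain $G$ from a free group by attaching surfaces along arbitrary nontrivial elements, so that bounding such a surface carries no information. It then has to be shown that the theory is stable and that no other long configurations appear.

Towers, solid solutions and shortening come from the work of Sela \cite{Se3,Se8} and Kharlampovich--Myasnikov \cite{KM}. Their theorems do not apply to $G$, and we replace their quantifier elimination by two arguments. The first minimizes an $L^2$-Betti number, using the notion of $L^2$-independence of Antol\'in and Jaikin-Zapirain \cite{AJ}. The second lets a finite group permute independent copies of a solution, and is modelled on the theorem of Dyer and Scott \cite{DS} that its fixed subgroup in a free group is a free factor. The resulting description of forking parallels that of Perin and Sklinos \cite{PS}.

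Section 2 contains preliminaries on towers, $L^2$-homology and JSJ-decompositions. Closed subgroups are introduced in Section 3, and their behaviour in ultrapowers is studied in Section 4. In Section 5 we construct $G$ and prove stability. Section 6 completes the proof of Theorem~\ref{main}.

\section{Preliminaries}

Throughout, $F$ is a finitely generated free group, $C_N(u)$ is a centralizer, and $N^U$ is an ultrapower. A subgroup is \emph{root-closed} if it contains all roots of its elements. A group is CSA if its maximal abelian subgroups are malnormal. Our CSA groups are torsion-free, so roots are unique.

\subsection{Floors and towers}

A compact connected surface with $\chi<0$ is \emph{small} if it is a pair of pants, a twice-punctured projective plane or a once-punctured Klein bottle. Otherwise it is \emph{large}. Finite covers of large surfaces are large. A \emph{surface vertex} of a splitting carries the group of a surface with $\chi<0$, and has exactly one edge for each boundary subgroup.

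A \emph{floor} over a CSA group $M$ is one of the following groups.
\begin{itemize}
\item The \emph{free floor} $M*\Z$.
\item An \emph{abelian floor} $M*_E(E\times\Z)$, where $E=C_M(u)$ and $u\neq1$.
\item A \emph{surface floor}. This is a graph of groups with a vertex $M$ and a surface vertex $Q$, whose boundary generators are identified with arbitrary nontrivial $u_j\in M$. The surface is a once-punctured torus or a sphere with four or five holes.
\end{itemize}
In the Bass--Serre tree of a floor, segments of length $3$ have trivial stabilizer. A \emph{tower} over $M$ is the result of finitely many successive floors. We call $T$ a \emph{weak tower} over $M$ if some $T*F$ is a tower over $M$. The first two facts below follow from normal forms.

\smallskip
(T1) If $T$ is a tower over $M$, then $M$ is root-closed in $T$, and tuples of $M$ which are conjugate in $T$ are conjugate in $M$.

(T2) If $M\subseteq M'$, the tower over $M'$ with the same attaching elements contains $T$. We call it the \emph{base change} of $T$. Homomorphisms from $T$ and $M'$ to a CSA group which agree on $M$ extend to it, provided the first is injective.

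(T3) Suppose each edge of a finite splitting of $H$ has trivial group, or joins one of some chosen large surface vertices to one of the remaining vertices. Then $H$ is a weak tower over the free product of the remaining vertex groups.

\smallskip
For (T3), cut each surface along one-sided and two-sided curves into once-punctured tori and spheres with four or five holes, and add one free generator for each curve.

Call a group \emph{loxodromic} if it is a torsion-free subgroup of $\SL_2(k)$, with $k$ algebraically closed of characteristic $0$, and no nontrivial element has trace $\pm2$. In such a group, two elements with a common eigenline commute, and no element exchanges two lines. So the group is CSA.

\begin{lemma}\label{linear}
A loxodromic embedding of $M$ extends, over a larger field, to a loxodromic embedding of any floor over $M$.
\end{lemma}

\begin{proof}
We use the method of \cite{Sh}. Let $t=\diag(s,s^{-1})$ with $s$ transcendental over $k$. If the $g_j\in\SL_2(k)$ have no zero entry and $n_j\ne0$, then $g_1t^{n_1}\cdots g_rt^{n_r}$ has nonconstant trace. Moreover, an element of a loxodromic group which sends an eigenline of one maximal abelian subgroup to an eigenline of another conjugates the first to the second. Inserting $t$ along the edge, we therefore get loxodromic embeddings of
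\begin{itemize}
\item abelian floors;
\item amalgams of loxodromic groups over a common maximal abelian subgroup;
\item HNN extensions over two maximal abelian subgroups which are conjugate in $\SL_2(k)$ but not in the group.
\end{itemize}
Conjugating first by generic matrices gives free floors and free products, with hyperbolic elements of transcendental trace.

For a surface floor, enlarge each boundary subgroup $\gen{u_j}$ of $Q$ to a copy $E_j$ of $C_M(u_j)$. By the above it suffices to embed the resulting group, with each $E_j$ conjugate to its given embedding. For the sphere with $n$ holes, this group is the amalgam of $E_1*E_2$ and $E_3*\dots*E_n$ over $u_1u_2=(u_3\cdots u_n)^{-1}$. Both elements have transcendental trace over $k$, so they become conjugate after a field isomorphism over $k$.

For the torus, the group is the HNN extension of $E*\gen a$ conjugating $a^{-1}$ to $a^{-1}u$. Let $u=\diag(\lambda,\lambda^{-1})$ and put
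\[a=\begin{pmatrix}\lambda s&s\\ \lambda s-s^{-1}&s\end{pmatrix}.\]
Then $a^{-1}$ and $a^{-1}u$ have the same trace. The leading coefficients of $a$ and $a^{-1}$ are $(1,1)^T(\lambda,1)$ and $(1,-\lambda)^T(1,-1)$. For $c=\diag(\mu,\mu^{-1})\in E$, the subwords $aca$, $a^{-1}ca^{-1}$, $aca^{-1}$, $a^{-1}ca$ contribute the factors
\[\lambda\mu+\mu^{-1},\qquad \mu+\lambda\mu^{-1},\qquad\lambda(\mu-\mu^{-1}),\qquad\mu-\mu^{-1}\]
to the leading coefficient of a trace. The first two are nonzero as $-I\notin E$, and the others vanish only for $c=1$. So $E*\gen a$ is embedded and loxodromic.
\end{proof}

\subsection{$L^2$-homology, tight subgroups}

Let $N$ be locally indicable. The division closure $D(N)$ of $\mathbb QN$ in the algebra of affiliated operators is a division ring \cite[Theorem 1.1]{JL}. For uncountable $N$ take the directed union. We use two properties.

\smallskip
(D1) If the $g_j$ lie in distinct left cosets of $H\subseteq N$, then $\sum g_jD(H)$ is a direct sum. This follows by clearing denominators and using orthogonality in $\ell^2(N)$.

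(D2) If the $N_i$ and their ultraproduct are locally indicable, then $D(\prod_UN_i)$ embeds in $\prod_UD(N_i)$. This restates L\"uck approximation \cite[Theorem 1.5]{JL}.

\smallskip
For $H\subseteq N$ let $V(H)=D(N)\otimes_{\Z H}I_H$, where $I_H$ is the augmentation ideal, and let $\partial h=1\otimes(h-1)$. Put $b(H)=\dim V(H)$, which does not depend on $N$. We call $H$ \emph{$L^2$-independent} in $N$ if $V(H)\to V(N)$ is injective.

For $H\ne1$, the space $H_1(H;D(N))$ has codimension one in $V(H)$. Nontrivial abelian groups are $D(N)$-acyclic. By Mayer--Vietoris, the vertex groups of an abelian splitting are therefore $L^2$-independent. If all edge groups are nontrivial, $H_1$ is the direct sum of the $H_1$ of the vertex groups. Also $b$ is additive on free products, and $b=1-\chi$ for surface groups. The \emph{complexity} of a finitely generated $H$ is $(b(H),b_1(H))$, ordered lexicographically, where $b_1$ is the ordinary Betti number.

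The group $N$ acts on $V(N)$ by $g\cdot v=gv+\partial g$. Each $g\ne1$ has a unique fixed point $p_g=(1-g)^{-1}\partial g$, shared by its centralizer. Let $\K$ be the class of locally indicable loxodromic groups in which $p_g\neq p_h$ whenever $[g,h]\ne1$. Nonabelian members have $b\ge2$.

\begin{lemma}\label{classK}
The class $\K$ is closed under subgroups, ultraproducts, directed unions and floors.
\end{lemma}

\begin{proof}
Subgroups are clear. An ultraproduct is loxodromic. By Hilbert's basis theorem, each nontrivial finitely generated subgroup of it maps nontrivially to some factor, so it is locally indicable. Now apply (D2). A directed union embeds in an ultraproduct.

Let $N$ be a floor over $M\in\K$. We may take $M$ finitely generated. Free and abelian floors retract onto $M$ with free kernel. For a surface floor, $N*\Z$ is a one-relator product of $M$ and a free group, whose relator is not a proper power. So $N$ is locally indicable \cite{Ho}.

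We treat free floors first, so that free groups belong to $\K$ when we reach surface floors. Suppose a finitely generated nonabelian $H\subseteq N$ fixes a point of $V(N)$. Vertex groups are $L^2$-independent, so $H$ contains an element $g$ which is hyperbolic in the Bass--Serre tree. Every cocycle $c:N\to\ell^2(N)$ has the form $c(h)=(1-h)\xi$ on $H$, with $\xi$ an affiliated operator. By the Tits alternative $H$ is nonamenable. Its spectral gap, applied to bounded truncations of $\xi$, gives $\xi\in\ell^2(N)$. So $c$ is bounded on $H$.

For a free floor, the cocycle of oriented edge paths contradicts this. Otherwise put $W=M$ for an abelian floor and $W=Q$ for a surface floor. Distinct edges at the vertex $W$ have noncommuting stabilizers, hence distinct fixed points in $V(W)$. Choose a $D(W)$-valued linear form separating the points of two consecutive edges of a translate of the axis of $g$. After clearing denominators, it assigns a vector of $\ell^2(W)$ to each edge at $W$. Along the path from a base edge to its translate by $h$, add the translated differences of these vectors at the vertices of type $W$. This defines a cocycle $c(h)$. Distinct vertices contribute orthogonal vectors, so $c(g^n)$ is unbounded, a contradiction.
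\end{proof}

From now on all groups, apart from the finite extensions in Section~4, belong to $\K$. For $B\subseteq N$ consider the bipartite graph whose vertices are the cosets $gB$ and the maximal abelian subgroups $E$ of $N$, with an edge when $gBg^{-1}\cap E\ne1$.

\begin{definition}
The subgroup $B$ is \emph{tight} in $N$ if this graph is a forest. An element $g$ is a \emph{link} for $B$ if $B$ and $gB$ have a common neighbour. We call $B$ \emph{firm} if it is $L^2$-independent in every group obtained from it by successively adjoining finitely many links.
\end{definition}

Tightness passes to ultraproducts. Suppose $B$ is tight, and enlarge pairwise nonconjugate maximal abelian subgroups $E_j$ of $B$ to abelian subgroups $E'_j$ of $N$. Then $B$ and the $E_j'$ generate their amalgam over the $E_j$, because reduced words give paths without backtracking. We write $B^+$ for the group generated by $B$ and all $C_N(u)$, $1\neq u\in B$. We write $B^c$ for the union of $B^+,B^{++},\dots$.

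\begin{lemma}\label{tight}
(a) If $g$ is a link for $B$, then $V(B)\to V(\gen{B,g})$ is onto.

(b) Firm subgroups, and in particular $L^2$-independent ones, are tight.

(c) Tightness is transitive.

(d) A finitely generated subgroup becomes firm after finitely many links are adjoined. This can be done invariantly under a finite group of automorphisms. The first assertion also holds for a subgroup finitely generated over an $L^2$-independent one.
\end{lemma}

\begin{proof}
(a) We have $\partial g=p_{u'}-gp_u$ for some $u,u'\in B$.

(b) An embedded cycle through $B$, with cosets $g_jB$, gives a relation $\sum g_j(p_{u_j}-p_{u_j'})=0$ in $V(\gen{B,g_1,g_2,\dots})$. Here $u_j,u_j'\in B$ do not commute. By (D1) the sum is nonzero in $V(B)$.

(c) Let $L$ be tight in $B$, and $B$ in $N$. An embedded cycle for $L$ in $N$ maps to a closed walk in the forest of $B$ which visits each abelian vertex once. This walk meets only one coset of $B$. So the cycle comes from a cycle for $L$ in $B$.

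(d) Adjoin links, or orbits of links, so as to minimize $b$, and use (a). Over an $L^2$-independent $A$, minimize the codimension of $V(A)$.
\end{proof}

\begin{lemma}\label{join}
A group is $L^2$-independent in its elementary extensions. If $A\subseteq B\subseteq N$, with $B$ $L^2$-independent in $N$ and $A^U$ in $N^U$, then $\gen{B,A^U}$ is $L^2$-independent in $N^U$.
\end{lemma}

\begin{proof}
By (D2), a derivation $N\to D(N)$ extends to a linear map $V(N^U)\to D(N)^U$. This gives the first assertion. If the derivation vanishes on $A$, the extension vanishes on $V(A^U)$. Now let $v\in V(B)$ and $w\in V(A^U)$ have sum zero in $V(N^U)$. Then $v$ comes from $V(A)$. So $v+w$ comes from $V(A^U)$, and hence is zero in $V(\gen{B,A^U})$.
\end{proof}

\subsection{JSJ-decompositions, bendings}

A \emph{pair} $(L,Y)$ consists of a finitely generated nonabelian group $L$ and a finitely generated subgroup $Y$ which is trivial or nonabelian. Its \emph{splittings} are the abelian splittings of $L$ with $Y$ elliptic. The pair is \emph{irreducible} if it has no nontrivial free splitting, no splitting with a large surface vertex, and $L$ is not an abelian floor over a subgroup containing $Y$.

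A freely indecomposable pair has a canonical JSJ-decomposition $\Lambda$, with the following properties \cite[Theorem 9.5 and \S5]{GL}.
\begin{itemize}
\item It is invariant under automorphisms preserving the conjugacy class of $Y$, and compatible with every splitting.
\item It is bipartite. The \emph{abelian} vertices carry maximal abelian subgroups. The \emph{main} vertices carry nonabelian groups.
\item Each main vertex is rigid (elliptic in all splittings) or a surface vertex. Any splitting cuts a surface vertex along a multicurve.
\item Noncyclic abelian subgroups are elliptic. So are the surface vertices of other splittings, except possibly pairs of pants.
\end{itemize}

For an abelian vertex group $E$, let $E^\flat$ be the root closure in $E$ of the subgroup generated by the incident edge groups. Replacing each $E$ by $E^\flat$ gives a subgroup $L^\flat$, from which $L$ is obtained by abelian floors. A \emph{leaf} of a splitting is a noncyclic abelian vertex with a single edge, whose group is a maximal cyclic subgroup of the vertex group.

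\begin{lemma}\label{jsj}
Let $(L,Y)$ be freely indecomposable.

(a) It is irreducible if and only if $\Lambda$ has no large surface vertex and $L^\flat=L$.

(b) If $\Lambda$ has no leaf, then $(L^\flat,Y)$ is freely indecomposable. Moreover $\Lambda$ arises from its JSJ-decomposition $\Lambda^\flat$ by cutting surfaces along multicurves and enlarging the $E^\flat$. In particular $(L^\flat,Y)$ is irreducible unless $\Lambda^\flat$ has a large surface vertex.
\end{lemma}

\begin{proof}
(a) Necessity is clear. A large surface vertex of any splitting lies in a surface vertex of $\Lambda$. The latter is large, as small surfaces have only finitely many multicurves. Suppose $L=L_0*_E(E\times\Z)$. Interior curves of surface vertices have cyclic centralizers, so all main vertices are elliptic in this splitting. Then $E\times\Z$ is an abelian vertex of $\Lambda$ whose edge groups lie in $E$.

(b) A splitting of $L^\flat$ extends to $L$ if the groups $E^\flat\ne E$ are elliptic in it. Collapse the edges of the decomposition of $L^\flat$, except those at cyclic vertices $E^\flat\neq E$. These vertices have valence at least two in the tree. By the Shenitzer-type theorem \cite[Theorem 18]{Wi}, a free splitting of $L^\flat$ would give one of a nonabelian vertex group, relative to $Y$ and its edge groups. (For the relative version amalgamate with $Y\times\Z$.) Noncyclic abelian groups are elliptic in it, so it would extend to $L$.

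Now cut the surfaces of $\Lambda^\flat$ along the multicurves determined by $\Lambda$. The nonabelian vertex groups of the result are elliptic in $\Lambda$. Each $E^\flat$ is elliptic in the result, by compatibility if it is cyclic. So the result extends to $L$, and the rigid vertices of $\Lambda$ are elliptic in it. So are the other surface vertices of $\Lambda$, as they are elliptic in $\Lambda^\flat$. The two splittings thus have the same nonabelian vertex groups, which gives the description.
\end{proof}

For an irreducible pair we refine $\Lambda$ by cutting each once-punctured Klein bottle along its unique two-sided nonseparating curve, inserting a cyclic vertex. All other essential two-sided curves in small surfaces bound M\"obius bands. Hence:

\smallskip
(E) In any splitting of an irreducible pair, each main vertex group lies in a group generated by an elliptic subgroup and roots of its elements. It is elliptic if edge stabilizers are root-closed.

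\smallskip
Let $H\subseteq N$ act on a bipartite tree with nontrivial edge stabilizers. Assume that the vertices on one side have distinct maximal abelian subgroups of $H$ as stabilizers, and fix a vertex $v_0$ on the other side. Choose $t_e\in C_N(H_e)$ equivariantly. If $e_1,e_1',\dots,e_n,e'_n$ is the path from $v_0$ to $v$, put $\gamma_v=\prod t_{e_j}^{-1}t_{e'_j}$. Then $\beta(h)=\gamma_{hv_0}h$ is a homomorphism, called a \emph{bending}. It is conjugation by $\gamma_v$ on $H_v$. By Lemma~\ref{tight}(a), $V(H)$ and $V(\beta H)$ have the same image in $V(N)$.

Bendings of an irreducible pair are taken along $\Lambda$, with $Y$ fixing $v_0$. If $Y=1$ we also allow a global conjugation. By the CSA property, the bendings are exactly the homomorphisms which fix $Y$ and are conjugations on the main vertex groups. The pair is \emph{solid} in $N$ if it is irreducible and all its bendings in $N$ are injective. Its bendings are then solid too.

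\begin{lemma}\label{bend}
Let $H\subseteq B$, with $B$ tight in $N$, and suppose all bendings of $H$ in $B$ along some tree are injective. Then so are all bendings in $N$, and those with image in $B$ are bendings in $B$. In particular, bendings of a tight subgroup are injective.
\end{lemma}

\begin{proof}
Write $t_e=t_e'b_e$ with $b_e\in B$, so that for edges at the same abelian vertex $t_e'^{-1}t'_{e'}$ is trivial or outside $B$. Bend first by the $b_e$. In the remaining bending, the nontrivial factors of $\gamma_{hv_0}$ trace a path without backtracking in the forest of $B$. So it either fixes $h$ or sends it outside $B$. For the last assertion take $B=H$, where bendings are products of Dehn twists.
\end{proof}

\begin{lemma}\label{descent}
Let $(L,Y)$ be irreducible, with $L\subseteq H$.

(a) In a splitting of $H$ as in (T3) with $Y$ elliptic, $L$ fixes one of the remaining vertices.

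(b) If $H$ is a floor over $M\supseteq Y$, then $L$ bends into $M$.
\end{lemma}

\begin{proof}
(a) Consider the minimal subtree of $L$. An edge with trivial stabilizer gives a free splitting. So does a surface vertex group which $L$ meets with infinite index, by cutting the noncompact cover along a proper arc. Finite index gives a large surface vertex.

(b) Only abelian floors remain. By (E) the main vertex groups lie in conjugates of $M$. So the retraction onto $M$ is a bending of $L$.
\end{proof}

\section{Closed subgroups}

\begin{definition}
Let $\C$ be the class of groups containing no solid pair $(L,1)$. A nonabelian subgroup $A$ is \emph{closed} in $N$, written $A\le N$, if every solid pair $(L,Y)$ in $N$ with $1\ne Y\subseteq A$ bends into $A$.
\end{definition}

The relation $\le$ is transitive, and is preserved by directed unions on either side. If $A\subseteq B$, $A\le N$ and $B$ is tight in $N$, then $A\le B$ by Lemma~\ref{bend}. By Lemma~\ref{descent}, $A$ is closed in every weak tower over it. For the same reasons $\C$ is closed under tight subgroups, weak towers and directed unions.

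\begin{lemma}\label{core}
Let $L$ be finitely generated and tight in $N\in\C$. Then $L$ is a weak tower over $1$. If $Y\subseteq L$ is finitely generated and nonabelian, $L$ is a weak tower over some $L_0$ with $(L_0,Y)$ solid in $N$.
\end{lemma}

\begin{proof}
We use induction on complexity, first with $Y=1$. Abelian $L$ are towers. An irreducible pair is solid by Lemma~\ref{bend}, which is impossible for $Y=1$. Otherwise $L$ is a free product, has a large surface vertex, or is an abelian floor. The factors, the groups complementary to the surface, or the base of the floor are finitely generated, tight and of smaller complexity. Conclude with (T3).
\end{proof}

\begin{proposition}\label{towers}
If $A\le N\in\C$, then $N$ is a directed union of tight subgroups which are weak towers over $A$. In particular $A$ is $L^2$-independent and satisfies the conclusions of (T1).
\end{proposition}

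\begin{proof}
Let $L=\gen{A,\bar b}$ with $\bar b$ finite. We first factor the inclusion $L\to N$ through a tower over $A$. Fix a loxodromic embedding of $A$. By Hilbert's basis theorem, the relations of $\bar b$ over $A$ follow from finitely many of them, in $\SL_2$ of any extension field. Let $Y\subseteq A$ be finitely generated and nonabelian, and contain their coefficients.

Take a finitely generated tight $H\supseteq\gen{Y,\bar b}$. Some $H*F$ is a tower over a solid $(H_0,Y)$, and $H_0$ is a bending of a subgroup of $A$. Add to $A$ one abelian floor for each parameter of this bending. This gives a tower $T_0$ through which the inclusion $H_0\to N$ factors. Let $T$ be the base change of $H*F$ to $T_0$. By (T2) there is a map $T\to N*F\to N$. By Lemma~\ref{linear}, the tuple $\bar b$ satisfies all its relations over $A$ in $T$. This is the factorization.

It follows that $A$ is $L^2$-independent in every such $L$, hence in $N$. By Lemma~\ref{tight}(d) we may assume $L$ is firm. We show by induction on the number of floors of $T$ that any firm $L$, finitely generated over $A$ and factoring through $T$, is a weak tower. Let $T$ be a floor over $T_1$, and consider the induced splitting of $L$.

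For a free or surface floor, argue as in Lemma~\ref{descent}(a). Then $L$ is a weak tower over the free product of $L\cap T_1$ and finitely many finitely generated groups. All of these are $L^2$-independent in $L$, hence firm. Apply the induction hypothesis and Lemma~\ref{core}.

For an abelian floor $T_1*_E(E\times\Z)$, pass to the free factor containing $A$ determined by the trivial edge groups. Intersect each abelian vertex group with the corresponding conjugate of $E$. We get a firm subgroup $L_0$ over which $L$ is a weak tower. The retraction $T\to T_1$, followed by the map to $N$, is a bending of $L_0$, so it is injective. Adjoin its parameters to $L_0$; the group obtained is firm. The bent copy is $L^2$-independent in it, since $H_1$ is the sum of the $H_1$ of the vertex groups and these have only been conjugated. So the bent copy is firm, and it factors through $T_1$.
\end{proof}

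\begin{lemma}\label{amalgam}
Let $A\le B$ and $A\le B'$ in $\C$. There is a group $B\otimes_AB'\in\C$, generated by closed copies of $B$ and $B'$, with the following properties.

(a) Homomorphisms from $B$ and $B'$ to a CSA group which agree on $A$ extend to it, if one of them is injective.

(b) If $A\le B_0\le B$, then $B_0\otimes_AB'\le B\otimes_AB'=B\otimes_{B_0}(B_0\otimes_AB')$.

(c) If $A$ is malnormal in $B$, then $B\otimes_AB'=B*_AB'$.
\end{lemma}

\begin{proof}
Suppose first that $B$ and $B'$ are weak towers. Take the subgroup generated by $B$ and $B'$ in the base change of $B*F$ to $B'$. By (T2) it has the extension property for maps injective on $B$, and the base change is its free product with $F$. The same property shows that exchanging $B$ and $B'$ gives the same group. So it is a weak tower over both, and by (T2) it preserves inclusions in each variable. Now pass to directed unions using Proposition~\ref{towers}.

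Part (b) follows from (a). In (c), the fixed set of a nontrivial element in the tree of $B*_AB'$ has diameter at most two. So this group is CSA, and (a) applies.
\end{proof}

\begin{lemma}\label{central}
Let $A\le N\in\C$. Enlarge pairwise nonconjugate maximal abelian subgroups of $A$ to root-closed abelian subgroups of $N$. Together with $A$ they generate a closed subgroup $A'$. In particular $A^c$ is closed and malnormal.
\end{lemma}

\begin{proof}
Let $T\subseteq N$, with $T*F$ a tower over $A$. By (T2), the abelian floors attached to conjugates of centralizers of elements of $A$ can be moved to the bottom. The group they form is a tower over its intersection with $A'$, since the enlarged subgroups are root-closed. So a solid pair in $T$ with $Y$ in this intersection bends into $A'$. Now let $T$ vary.

Finally, $A^c$ contains the centralizers of its nontrivial elements, and satisfies (T1). So it is malnormal.
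\end{proof}

We turn to ultraproducts. Let $N$ be a floor over $M$. For a free or abelian floor let $X$ be the Bass--Serre tree. For a surface floor, replace each vertex of type $Q$ by the Cayley graph of $Q$ with the boundary cosets coned off, and identify the cone points with the adjacent vertices of type $M$. Let $o$ be the vertex fixed by $M$.

These graphs are hyperbolic and the actions are acylindrical, with constants independent of $M$ and of the attaching elements. Indeed, consider an element almost fixing the ends of a long geodesic. If the geodesic crosses many pieces, the element shifts a long segment of the tree by a bounded amount, and is determined by the shift. Otherwise it preserves a piece containing a long subsegment, and $Q$ acts acylindrically on that piece \cite[Proposition 5.2]{Os}.

In such an action, a point moved at most $s\ge1$ by $a\neq1$ is within $O(s)$ of the quasi-axis of $a$, or of the bounded set of almost fixed points if $a$ is elliptic. Here we use the uniform lower bound on stable lengths \cite[Lemma 2.2]{Bow}. Commuting elements share these sets. This gives, with uniform constants:

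\smallskip
(G) If commuting nontrivial elements $a,a'$ move $x,x'$ by at most $s$, then $d(a^nx,x')=O(s)$ for some $n$. Every root of $a$ moves $x$ by $O(s)$.

\smallskip
Let $N_i$ be floors of one type over $M_i$. Let $N^b\subseteq\prod_UN_i$ be the group of elements moving $o$ a bounded distance. For free and surface floors, $N^b$ is the floor of that type over $\prod_UM_i$. In the surface case, reduced words containing nonstandard powers of boundary elements are nontrivial by Baumslag's lemma on large powers \cite{Bm}. For abelian floors, $N^b$ is the extension of a centralizer of $\prod_UM_i$ by $\Z^U$.

\begin{lemma}\label{bounded}
Every solid pair $(L,Y)$ in $\prod_UN_i$ with $Y\subseteq N^b$ bends into $N^b$.
\end{lemma}

\begin{proof}
Choose finite subsets $S_v$ of the vertex groups of $\Lambda$ which, with the stable letters, generate $L$. Let the sets at the main vertices include generators of $Y$ and a nontrivial element of each edge group. As $L^\flat=L$, we may also assume that each chosen element of an abelian vertex has a power generated by chosen elements of its edge groups.

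For a main vertex $v$, choose in each coordinate a point $o_v$ minimizing the displacement of $S_v$. At the vertex containing a nontrivial $Y$, take $o_v=o$ instead. Let $s$ be the largest of these displacements.

Transport the points $o_v$ along the edges to an adjacent abelian vertex. They are moved at most $s$ by commuting nontrivial elements. By (G), we can choose bending parameters which bring them within $O(s)$ of one point, and the chosen elements of the abelian vertex move that point by $O(s)$. After this bending, a generating set of $L$ moves the base point by $O(s)$. If $s$ is bounded we are done, after a conjugation if $Y=1$.

Otherwise rescale by $s$. The bending is injective, so $L$ acts on a limit $\mathbb R$-tree with $Y$ elliptic. Arc stabilizers are abelian, and stabilizers of tripods and of unstable arcs are trivial \cite[Theorem 4.4, Lemma 4.7]{GH}. Arc stabilizers are root-closed by (G).

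As $(L,Y)$ is freely indecomposable, the minimal subtree is a graph of simplicial, surface and axial actions \cite[Theorem 5.1]{Gu}. A surface action carries an arational foliation, so it gives a large surface vertex. An axial action exhibits $L$ as an abelian floor. Hence the tree is simplicial, and all main vertex groups are elliptic by (E). The one containing a nontrivial $Y$ fixes the unique fixed point $o$ of $Y$. This contradicts the choice of $s$.
\end{proof}

\begin{proposition}\label{ultra}
The class $\C$ is closed under ultraproducts. If $M_i\le N_i\in\C$, then $\prod_UM_i\le\prod_UN_i$.
\end{proposition}

\begin{proof}
For the first assertion put $M_i=Y=1$. Let $(L,Y)$ be solid in $\prod_UN_i$, with $Y\subseteq\prod_UM_i$. By Lemma~\ref{core} and Proposition~\ref{towers}, we may assume that $N_i$ is a tower over $M_i$.

The bent generators of $L$ are fixed words in elements of $L$ and in parameters which are subject only to commutation relations. So we can choose, coordinate by coordinate, a bending which uses the fewest initial floors. If it uses any, Lemmas \ref{bounded} and \ref{descent} remove the top one. Hence $L$ bends into $\prod_UM_i$. For $M_i=1$ this contradicts solidity.
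\end{proof}

\section{Symmetry in ultrapowers}

Let $\Pi$ be the alternating group of degree $5$. A \emph{section} of an extension $\Gamma$ of $L$ by $\Pi$ is a subgroup mapping isomorphically onto $\Pi$. A \emph{triple} $(\Gamma,L,Z)$ consists of a finitely generated $L\in\C$, an extension having a section, and a subgroup $Z\subseteq L$. The subgroup $Z$ is either trivial, or finitely generated, nonabelian and normalized by a given section $s_0$.

A \emph{marking} of an $L$-tree is an $L$-equivariant map $s\mapsto v(s)$ from sections to vertices such that $Z$ fixes $v(s_0)$. The triple is \emph{full} if $L$ has no marked splitting of the following kinds:

\smallskip
(i) a nontrivial free splitting;

(ii) a splitting with an unmarked vertex obtained from a large surface vertex by abelian floors along disjoint simple closed curves;

(iii) a $\Gamma$-invariant splitting with an unmarked $\Gamma$-orbit of leaves, each $v(s)$ being fixed by $s$.

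\smallskip
A \emph{cut} is a cocompact $\Gamma$-tree with $Z$ elliptic, in which every edge $e$ is fixed by a section $s_e$ and $L_e$ is trivial or cyclic. Then $\Gamma_e=L_e\times s_e$, so $s_e$ is unique. The vertex stabilizers are triples, with trivial third entry outside the orbit of the vertex fixed by $Z$.

A triple is \emph{terminal} if $L$ is abelian, or $L$ is centralized by a section, or $Z\ne1$ and $(L,Z)$ is freely indecomposable with $(L^\flat,Z)$ irreducible.

\begin{lemma}\label{cuts}
The vertex triples of a cut of a full triple are full. A full triple which is not terminal has a cut whose vertex triples are terminal or of smaller complexity.
\end{lemma}

\begin{proof}
Suppose a vertex of a cut has a forbidden marked splitting. Blow up the vertex to this splitting, attach each incident edge $e$ at $v(s_e)$, and collapse the old edges. The fixed subtree of each section becomes one vertex. This gives a marked splitting of $L$ of the same kind.

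Now let the triple be full and not terminal. Suppose $(L,Z)$ splits freely. By Stallings' theorem $\Gamma$ splits over a finite subgroup relative to $Z$. (If $Z\neq1$, amalgamate first with $Zs_0\times\Z$.) If the edge group is not a section, each section fixes a unique vertex, contradicting (i). So this splitting is a cut, and its vertex groups are proper free factors of $L$.

Otherwise $\Gamma$ acts on the tree of the canonical JSJ-decomposition $\Lambda$ of $(L,Z)$.

Suppose a section fixes a surface vertex, possibly a pair of pants. A finite group of automorphisms of a surface group preserving the boundary structure acts faithfully on a circle, so it is cyclic or dihedral. Hence the section centralizes the vertex group and fixes the adjacent edges. Collapsing the other orbits of edges gives a cut. The surface is terminal, and the other vertex groups have smaller $b$.

Suppose a section fixes a noncyclic abelian vertex which has at most two edges in $\Lambda$, all cyclic. The stabilizer in $\Gamma$ of such an edge is an extension of $\Z$ by $\Pi$. It splits, as $\Pi$ is perfect and $H^2(\Pi,\Z)=0$. Again we get a cut by collapsing the other edges. If two nonabelian vertices remain, they have smaller $b$. If one remains, it has the same $b$ and smaller $b_1$.

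If neither case occurs, $\Lambda$ has no leaf by (iii). By Lemma~\ref{jsj}(b), a large surface of $\Lambda^\flat$ would correspond to a subgraph of $\Lambda$ made of surface vertices and abelian vertices with at most two cyclic edges. No section fixes a vertex above this subgraph. Collapsing it, and all edges not adjacent to it, contradicts (ii). So $(L^\flat,Z)$ is irreducible. It is tight, hence solid, so $Z\ne1$ and the triple is terminal.
\end{proof}

\begin{lemma}\label{full}
Let $\Pi$ act on $N\in\C$. Let $Z$ be a finitely generated invariant subgroup, trivial or nonabelian. Let $(L,Y)$ be solid in $N$, with $1\ne Y\subseteq\gen{Z,C_N(\Pi)}$. Then $L$ bends into a tight invariant subgroup $H$ such that $(H\rtimes\Pi,H,Z)$ is a full triple, with $s_0=\Pi$.
\end{lemma}

\begin{proof}
Let $H_1\supseteq Y$ be generated by $Z$ and finitely many fixed elements. By Lemma~\ref{tight} there is a finitely generated tight invariant $H$ containing $H_1$ and a bending $L'$ of $L$, such that $V(H)$ is spanned by $V(H_1)$ and the $V(\sigma L')$, $\sigma\in\Pi$. Choose $H$ of least complexity. Note that $H_1$ fixes $v(\Pi)$ in any marked tree.

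In case (iii), $H$ arises by abelian floors from an invariant subgroup containing $H_1$. Bend $L'$ into that subgroup. This preserves the spans and contradicts minimality.

In cases (i) and (ii), Lemma~\ref{descent} bends every $\sigma L'$ into one subgroup which contains $H_1$ and has smaller $b$ than $H$. This contradicts the spanning property.
\end{proof}

The next theorem plays the role of Sela's bound on families of solid solutions \cite{Se3}.

\begin{theorem}\label{elementary}
A nonabelian group $A\in\C$ is closed in its elementary extensions.
\end{theorem}

\begin{proof}
By Lemma~\ref{join} it suffices to treat $A^U$. Let $P$ be generated by the five natural copies of $A^U$ in the fivefold iterated ultrapower. Lemma~\ref{join} shows inductively that $P$ is $L^2$-independent there, so $P\in\C$. If $A\subseteq\SL_2(k)$, the five copies of $k^U$ are linearly disjoint over $k$. So $\Pi$ acts on $P$ by permuting the copies.

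Let $(L,Y)$ be solid in the first copy, with $1\ne Y\subseteq A$. Take $H$ from Lemma~\ref{full}, with $Z=1$.

We claim that the group of a full triple with $Z=1$ acts on a tree with abelian edge stabilizers and an injective marking, all unmarked vertices having abelian stabilizers. Injectivity implies that the stabilizer of $v(s)$ centralizes $s$. For an abelian group take a star with one extremity for each section. For a group centralized by a section take a point. In general, use induction along the cut of Lemma~\ref{cuts}: blow up all its vertices and collapse the old edges, as in that proof.

Apply the claim to $H$. By (E) and uniqueness of roots, each main vertex group $W$ of $L$ is conjugate to a group centralized by a section. The group $W$ is finitely generated, since abelian subgroups of weak towers over $1$ are. So a generating tuple $\bar w=(\bar w_i)$ of $W$ is conjugate to its copy in the second $A^U$. By \L o\'s's theorem, $\bar w$ is conjugate in $A^U$ to the constant tuple $\bar w_i$ for almost all $i$.

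By Hilbert's basis theorem, taking the $i$-th coordinates of the generators defines a homomorphism $L\to A$ for almost all $i$. It fixes $Y$ and is a conjugation on each main vertex group. So it is a bending.
\end{proof}

\begin{theorem}\label{heir}
If $M\le N\in\C$, then $\gen{N,M^U}=N\otimes_MM^U\le N^U$.
\end{theorem}

\begin{proof}
Let $M_0=M$, $M_{n+1}=M_n^+$ and $K=M^c$, computed in $N$.

\smallskip\noindent\emph{Reduction to $K$.} By Proposition~\ref{ultra}, $M_n^U\le N^U$. For $1\neq u\in M_n$, the group $C_N(u)C_{M_n}(u)^U$ is root-closed in $C_N(u)^U$. So Lemma~\ref{central} gives
\[\gen{M_{n+1},M_n^U}=M_{n+1}\otimes_{M_n}M_n^U\le N^U.\]
By induction and Lemma~\ref{amalgam}(b), $M_n\otimes_MM^U\le M_n^U$. Hence $K\otimes_MM^U\le K^U$. By Lemma~\ref{amalgam} again, it suffices to prove that $A=\gen{N,K^U}$ equals $N*_KK^U$ and is closed in $N^U$.

The equality follows floor by floor from Proposition~\ref{towers}, (T2) and the description of $N^b$. By Lemma~\ref{join}, $A$ is tight.

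\smallskip\noindent\emph{Sections.} Let $P\in\C$ be the amalgam of five copies of $N$ over the malnormal subgroup $K$, permuted by $\Pi$. In the tree of this amalgam $\Pi$ fixes only the vertex $K$. It follows that in $P\rtimes\Pi$:
\begin{itemize}
\item all sections are conjugate to $\Pi$, whose centralizer in $P$ is $K$;
\item a section normalizing a nontrivial abelian subgroup of $P$ centralizes it;
\item a nontrivial element of $P$ is centralized by at most one section.
\end{itemize}
These statements pass to $P^U\rtimes\Pi$, with $K^U$ in place of $K$. Compute $P^+$ in $P^U$, and put $B=\gen{P^+,K^U}$. Give the section $g\Pi g^{-1}$, for $g\in P^U$, the \emph{colour} $gB$.

All sections of $P^+\rtimes\Pi$ have colour $B$. Indeed, $P^+$ is an amalgam of $P$ with centralizers, and a section fixes a vertex of its tree. After conjugation in $P^+$, the section either lies in $P\rtimes\Pi$ or centralizes a nontrivial element of $P$. In the latter case it again lies in $P\rtimes\Pi$, by uniqueness and elementarity.

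\smallskip\noindent\emph{Closedness.} Let $(L,Y)$ be solid in $N^U$, with $1\ne Y\subseteq A$. Regard $N$ as the first copy. Apply Lemma~\ref{full} in $P^U$, with a suitable nonabelian $Z\subseteq P$, and cut $H$ repeatedly using Lemma~\ref{cuts}.

We claim that in each triple obtained, all sections have one colour. A terminal triple of one of the first two kinds has a unique section. In one of the third kind, the irreducible subgroup is solid, so it bends into $P$ by Theorem~\ref{elementary}. The whole group then lies in $P^+$. In a cut, every section fixes a vertex and adjacent vertices share a section. The claim follows by induction.

Applying it to $\Pi$ and its conjugates under $H$ gives $H\subseteq B$. So $L$ bends into $B$.

Compose this bending with the retraction $P^U\to N^U$ identifying the five copies. Each nontrivial element of $P$ is conjugate into a copy of $N$ or has cyclic centralizer. So we get a bending of $L$ into the group generated by $A$ and the $C_N(u)^U$, for $u\in N$ not conjugate into $K$. For such $u$ the group $C_A(u)=C_N(u)$ is root-closed in $C_N(u)^U$. As $A$ is tight, the group generated is a directed union of towers over $A$. Thus $L$ bends into $A$.
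\end{proof}

\section{The construction}

The finitely generated nonabelian groups in $\C$ are weak towers over $1$, so there are countably many. With closed embeddings they have joint embedding, by free products, and amalgamation, by Lemma~\ref{amalgam}.

Call a group $G$ \emph{rich} if it is the union of a chain $G_0\le G_1\le\cdots$ of such groups and, for any two such groups $A\le B$ with $A\le G$, there is a closed embedding of $B$ in $G$ over $A$. By the usual Fra\"iss\'e--Hrushovski argument, every union of such a chain is closed in a rich group. By back-and-forth, closed embeddings between rich groups are elementary.

Fix a rich group $G$ and let $T_G=\Th(G)$. By Proposition~\ref{ultra} and Lemma~\ref{join}, all models of $T_G$ lie in $\C$.

\begin{proposition}\label{types}
Let $A\le N\models T_G$.

(a) If $A\le B\in\C$, then $B$ has a closed embedding over $A$ in an elementary extension of $N$.

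(b) If also $A\le N'\models T_G$, then $A$ has the same type in $N$ and $N'$.
\end{proposition}

\begin{proof}
(a) Suppose first that $B$ is a floor. Take $N\preceq G^U$; then $A\le G^U$ by Theorem~\ref{elementary}. The coordinates of the attaching elements define floors $B_i$ over $G$. Choose rich groups $G_i'$ with $B_i\le G_i'$. Then $G\preceq G_i'$, and
\[B\le B\otimes_AG^U\le\textstyle\prod_UB_i\le\prod_UG_i'.\]
The last relation is Proposition~\ref{ultra}. The middle one is Lemma~\ref{bounded} for free and surface floors, and Lemma~\ref{central} for abelian floors. Iterating gives (a) for towers, hence for weak towers.

In general, $B$ is a directed union of tight weak towers $T_j$, and $T_j\le N_j$ for some $N_j\succeq N$. For a cofinal ultrafilter $U$ we have $B\subseteq\prod_UT_j\subseteq B^U$. The middle group is tight, and $B\le B^U$ by Theorem~\ref{elementary}. Hence $B\le\prod_UT_j\le\prod_UN_j$.

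(b) By (a), embed $N$ as a closed subgroup of some $N_1'\succeq N'$ over $A$. Then embed $N_1'$ as a closed subgroup of some $N_1\succeq N$ over $N$, and continue. The two elementary chains have the same union.
\end{proof}

Let $\M$ be a monster model of $T_G$.

\begin{theorem}\label{stable}
The theory $T_G$ is stable. Let $A\subseteq B\cap B'$, with $A$, $B$ and $B'$ closed in $\M$. Then $B\perp_AB'$ if and only if $\gen{B,B'}=B\otimes_AB'\le\M$.
\end{theorem}

\begin{proof}
Let $M\preceq N$ and $M\preceq M'$, and suppose $\tp(N/M')$ is an heir of $\tp(N/M)$. Then $\tp(M'/N)$ is realized inside some $M^U\preceq N^U$. By Theorem~\ref{heir} and Lemma~\ref{amalgam}(b), the group $\gen{N,M'}$ is $N\otimes_MM'$ and is closed. By Proposition~\ref{types}(b) this determines $\tp(N/M')$. So types over models have unique heirs, which is equivalent to stability.

For each model $S\supseteq A$, Proposition~\ref{types} gives a unique type of $B$ over $S$ for which $\gen{B,S}=B\otimes_AS$ is closed. By Lemma~\ref{amalgam}(b) these types cohere to an $A$-invariant global type. In a stable theory this is the unique nonforking extension of $\tp(B/A)$. Restrict it to $B'$.
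\end{proof}

\section{Proof of the main theorem}

Let $\Sigma$ be the family of centralizers $C_\M(u)$, $u\ne1$. Let $\cl(A)$ be the set of imaginaries which are $\Sigma$-analysable over $A$. We recall from \cite[\S3]{PW} that $\cl$ is a closure operator, and that $A\perp_CB$ implies $\cl(AC)\cap\cl(BC)=\cl(C)$. Also $\tp(a/A)$ is foreign to $\Sigma$ if and only if $a\perp_A\cl(A)$.

\begin{lemma}\label{onebased}
If $e\in\cl(A)$ and $A\subseteq B$, then $\Cb(e/B)\subseteq\acl(eA)$.
\end{lemma}

\begin{proof}
Let $M$ be a model, $1\neq u\in M$, and $\bar c$ a tuple in $C_\M(u)$. By Lemma~\ref{central}, the amalgam of $M$ with the root closure of $\gen{C_M(u),\bar c}$ is closed. So $\tp(\bar c/M)$ is determined by the type of $\bar c$ over $C_M(u)$ in the abelian group $C_\M(u)$. Thus centralizers carry only their group structure, and are one-based. One-basedness is preserved under analysis \cite{Wa04}.
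\end{proof}

\begin{lemma}\label{foreign}
Let $M\preceq N\preceq\M$, and let $K=M^c$, computed in $N$. Then $N\perp_K\cl(M)$. If the conjugacy class of a finite tuple of $N$ lies in $\cl(M)$, the tuple is conjugate into $K$.
\end{lemma}

\begin{proof}
Let $S\supseteq K$ be a model with $N\perp_KS$. Then $N*_KS$ is closed, and nontrivial elements of $S$ have the same centralizers in it as in $S$. Enlarge finitely many of these centralizers to root-closed abelian subgroups of $\M$, obtaining $S'\supseteq S$. By Lemma~\ref{central}, both $S'$ and $N*_KS'$ are closed. So $N\perp_KS'$. Hence $\tp(N/K)$ is foreign to $\Sigma$, which gives the first assertion.

In the second assertion the class therefore lies in $\acl(K)$. Take a copy $N'$ of $N$ over $\acl(K)$, independent from $N$ over $K$. The tuple is conjugate to its copy, and by Proposition~\ref{towers} this happens in the closed subgroup $N*_KN'$. So it fixes an edge of the tree of this amalgam.
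\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $G$ is countable and loxodromic, so it embeds in $\SL_2(\mathbb C)$. By richness it contains a four-holed sphere floor attached to $h^{-1},g,g,g$. This proves (iii), and (i) is Theorem~\ref{stable}.

Suppose $a_0,\dots,a_5$ witness $5$-ampleness. We may assume that the parameters form a model $M$ and that each $a_i$ is a model containing $M$; see \cite[Remark 2.3]{BMZ}. Put $A_i=\acl(a_0\dots a_i)$ and $A_{-1}=\acl(M)$. Then
\begin{equation}\label{inter}
\acl(A_ia_k)\cap A_{k-1}=A_i\qquad(-1\le i<k).
\end{equation}
This follows by descending induction on $i$. For $i\le k-2$ the intersection lies in $A_{i+1}$. By (ii) of Definition~\ref{ample} it then lies in $\acl(A_ia_{i+2})$, and (iii) applies.

Choose models $N_1\supseteq a_0a_3$, $N_2\supseteq a_3a_5$ and $R\supseteq a_0a_5$. Take each independent, over the indicated pair, from everything chosen before. Then $N_1\perp_{a_3}N_2$. Compute $B=a_3^c$ and $J=M^c$ in $N_1$, and put $N_2'=\gen{B,N_2}$. By Theorem~\ref{stable} and Lemmas \ref{amalgam} and \ref{central},
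\[P=\gen{N_1,N_2}=N_1*_BN_2'\le\M .\]
Let $H=P\cap R^+$, with $R^+$ computed in $\M$. Note that $H$ contains $a_0$ and $a_5$.

\medskip\noindent\emph{Step 1. A finite tuple of $B$ which is conjugate into $H$ is conjugate in $B$ into $J$.}

Let $e_0$ be its conjugacy class. Then $e_0\in\acl(N_1)\cap\cl(a_3)\cap\cl(R)$. By the choice of $R$ we get $e_0\in\cl(a_0a_5)$. Let $e=\Cb(e_0/A_5)$. By the choice of $N_1$ it lies in $\acl(a_0a_3)$. It is definable over a Morley sequence of $\tp(e_0/A_5)$, so it lies in $\cl(a_3)\cap\cl(a_0a_5)$.

The canonical base $\Cb(e/a_0a_4a_5)$ lies in $\acl(a_0a_4)$ by (ii), and in $\acl(A_3a_5)$ by Lemma~\ref{onebased}. Two applications of (\ref{inter}) put it in $A_0$. So $e\perp_{a_0}a_5$, and therefore $e\in\cl(a_0)$. Since $a_0\perp_{a_2}a_3$, also $e\in\cl(a_2)$.

By Lemma~\ref{onebased} and (\ref{inter}),
\[\Cb(e/A_2)\subseteq\acl(a_0a_3)\cap A_2=A_0.\]
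Thus $e\perp_{a_0}a_1a_2$. This gives $e\perp_{a_1}a_2$ and $e\perp_{a_0a_2}a_1$. Using Lemma~\ref{onebased} once more,
\[\Cb(e/a_1a_2)\subseteq\acl(a_1)\cap\acl(ea_2)\subseteq\acl(a_1)\cap\acl(a_0a_2)=\acl(M).\]
So $e\perp_Ma_2$, whence $e\in\cl(M)$. As $e_0\perp_{Me}a_3$, we get $e_0\in\cl(M)$. By Lemma~\ref{foreign} the tuple is conjugate into $J$. The conjugation can be done in $B$, since $B$ is closed.

\medskip\noindent\emph{Step 2. Let $\Omega=N_1*_JN_2'$, and let $\pi:\Omega\to P$ be the natural map. There is a homomorphism $\lambda:H\to\Omega$ which fixes $a_0$ and $a_5$ and satisfies $\pi\lambda=\mathrm{id}$.}

The edges of the tree of $P$ are the cosets $gB$. Suppose an edge has nontrivial stabilizer in $H$. By Step 1 and malnormality of $J$, this stabilizer fixes exactly one coset of $J$ inside $gB$. Select that coset. For the other edges select cosets of $J$ in any $H$-equivariant way. The edge $B$ is fixed by $M$, so its selected coset is $J$.

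For $h\in H$, take a sequence of adjacent edges from $B$ to $hB$. Take representatives $1=g_0,g_1,\dots,g_n=h$ of their selected cosets. Each $g_{j-1}^{-1}g_j$ lies in $N_1$ or $N_2'$, according to the type of the common vertex. Let $\lambda(h)$ be the product of these elements in $\Omega$. It depends neither on the representatives nor on the sequence, and it has the required properties.

\medskip\noindent\emph{Step 3. In $\Omega$, the group $\gen{a_0,a_5}$ is $a_0\otimes_Ma_5$ and is closed.}

By Lemma~\ref{amalgam}(c) and Proposition~\ref{types}, embed $\Omega$ as a closed subgroup of $\M$ over $N_2'$. The image $a_0^*$ of $a_0$ has the same type as $a_0$ over $J$, and $a_0^*\perp_Ja_5$.

Let $J_0=M^c$, computed in $a_0$. Lemma~\ref{foreign} gives $a_0\perp_{J_0}J$, so $a_0^*\perp_{J_0}a_5$. By Lemma~\ref{onebased} and (\ref{inter}),
\[\Cb(J_0/a_5)\subseteq\acl(a_0)\cap\acl(a_5)=\acl(M).\]
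Hence $a_0^*\perp_Ma_5$, and Theorem~\ref{stable} applies.

\medskip
We can now conclude. As $\lambda$ is injective, $\gen{a_0,a_5}$ is $a_0\otimes_Ma_5$ in $P$ as well. Let $(L,Y)$ be solid in $\M$, with $1\ne Y\subseteq\gen{a_0,a_5}$. Since $P$ is closed, we may assume $L\subseteq P$. Since $R$ is closed, $L$ is a bending of a subgroup of $R$. So $L\subseteq R^+$, and hence $L\subseteq H$.

Composing a bending of $\lambda L$ in $\Omega$ with $\pi$ gives a bending of $L$, which is injective. So $\lambda L$ is solid in $\Omega$. By Step 3 it bends into $\gen{a_0,a_5}$. Applying $\pi$, so does $L$.

Thus $\gen{a_0,a_5}=a_0\otimes_Ma_5\le\M$. By Theorem~\ref{stable} we get $a_0\perp_Ma_5$, contrary to (i) of Definition~\ref{ample}.
\end{proof}

\end{document}
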